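# Virtual classes of moduli of sheaves on surfaces with $p_g>0$, and the Vafa–Witten instanton series in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth projective surface with $b_1=0$ and $p_g>0$. We prove a closed formula, in terms of Seiberg–Witten invariants, for all descendent integrals on Gieseker moduli spaces of sheaves of any rank on $S$. We deduce the algebraic Mariño–Moore formula, a universal formula for virtual complex cobordism classes, and an explicit theta function formula for virtual $\chi_y$-genera in every rank. In rank two this proves the instanton part of the Vafa–Witten formula and its refinement conjectured by Göttsche and Kool.

## 1. Introduction

Gross and Upmeier [GU] built vertex $F$-algebras as a first step towards computing refined invariants by wall-crossing. Their motivating examples are $K$-theoretic Donaldson and Vafa–Witten invariants of surfaces, and the universal refinement is complex cobordism. We compute such invariants for surfaces with a holomorphic 2-form, using Mochizuki's form of wall-crossing.

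Throughout, $(S,H)$ is a smooth connected polarized complex surface with $b_1=0$ and $p_g>0$. Write $K=K_S$, $\chi=\chi(\mathcal O_S)$ and $c_2=c_2(S)$. Let $\mathcal M=\mathcal M_r(\xi,N)$ be the moduli space of Gieseker semistable sheaves $E$ of rank $r\ge1$ with $c_1(E)=\xi$ and $\chi(E)=N$. Its virtual dimension is
$$\mathrm{vd}=-2rN+\xi^2-r\xi K+(r^2+1)\chi .$$
If all semistable sheaves are stable, $\int_{\mathcal M}$ means integration over the virtual class. Otherwise it means Mochizuki's invariant (§2.1).

Sums over $\beta$ run over $(\beta_1,\dots,\beta_{r-1})\in H^2(S,\mathbb Z)^{r-1}$. We put $SW(\beta)=\prod_jSW(\beta_j)$ and $\epsilon=e^{2\pi i/r}$.

### 1.1 Previous results

- Mochizuki [Mo] reduced descendent integrals to Seiberg–Witten invariants and unevaluated integrals over products of Hilbert schemes.
- Göttsche, Nakajima and Yoshioka [GNY] evaluated this reduction for rank two Donaldson invariants, proving Witten's formula.
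- On K3 surfaces the integrals reduce to rank one [Yo, Ob]. In rank one, closed formulas are known for special integrands, such as Lehn's formula [MOP].
- Kuhn, Leigh and Tanaka [KLT] proved the blow-up formula for virtual $\chi_y$-genera. Arbesfeld, Kool and Laarakker [AKL] proved the *vertical* (monopole) part of the rank two Vafa–Witten formula.

The instanton part of the Vafa–Witten formula [VW], its refinements [GK1, GK2], and the higher rank Donaldson formula [MM, GK3] have remained conjectural. Explicit Euler characteristic formulas were conjectured for $r\le5$ [GKL]. Joyce [J] has announced a proof that universal formulas of the expected shape exist in all ranks. See [GKMT] for the status in October 2026.

### 1.2 The closed formula

Let $\mathbb E$ be the universal sheaf, twisted by a rational line bundle on $\mathcal M$ so that $c_1(\mathbb E)=\xi$. For a $K$-theory class $W$, let $\operatorname{tr}F(W)$ be the sum of $F$ over the Chern roots, so that $\operatorname{tr}x^k=k!\operatorname{ch}_k$.

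Let $(R,\mathfrak m)$ be a local Artinian $\mathbb C$-algebra. A *potential* consists of $g,V\in\mathfrak m[x]$ and $J\in H^2(S)\otimes\mathfrak m[x]$. Put
$$\Phi(\mathbb E)=\exp\Big(-\operatorname{tr}g(R\Gamma\mathbb E)-\int_S\operatorname{tr}(\partial^{-1}J)(\mathbb E)-\int_S\mathrm{pt}\cdot\operatorname{tr}V(\mathbb E)\Big).$$
Grothendieck–Riemann–Roch gives
$$\operatorname{tr}g(R\Gamma\mathbb E)=\int_S\operatorname{tr}\big(\partial^{-2}g-\tfrac K2\partial^{-1}g+\chi\,\mathrm{pt}\,g\big)(\mathbb E).\tag{1.1}$$
So $\Phi$ generates all polynomials in the *descendents* $\int_S\gamma\operatorname{ch}_k(\mathbb E)$, $\gamma\in H^*(S)$.

**The curve.** Put
$$x=v+\lambda(w-w^{-1}),\qquad w^*=-1/w,\qquad F^*(w)=F(w^*).$$
A polynomial $F(x)$ decomposes as $F_0+F_-+F_-^*$, with $F_-=\sum_{k>0}F_kw^{-k}$. Define $\lambda,v\in R[\Lambda]$ and $Y$ by
$$\lambda=\Lambda e^{g_0/2r},\qquad rv=\lambda g_1,\qquad Y=(\lambda w)^r\hat Y,\qquad \hat Y=e^{g_-}.$$
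These equations say that $YY^*=(-1)^r\Lambda^{2r}e^g$ and $Y=x^r+O(x^{r-2})$.

Let $\Upsilon=Y-Y^*$. Then $\Upsilon/(w+w^{-1})$ is a polynomial in $w-w^{-1}$. Hensel's lemma gives a unique factorization
$$\Upsilon=(-1)^{r-1}\kappa\,(w+w^{-1})MM^*,\qquad M=e^{\mu}\prod_{j=1}^{r-1}Q_j,\qquad Q_j=1+\frac{\omega_j}w,\tag{1.2}$$
where $\mu$ is a nilpotent polynomial in $w^{-1}$ without constant term, and $\omega_j\equiv-ie^{\pi ij/r}\bmod\mathfrak m$.

Put $Q_j^\flat=1+\omega_j^*/w$. For $I\subset\{1,\dots,r-1\}$, let $M_I$ be $M$ with $Q_j$ replaced by $Q_j^\flat$ for $j\in I$, and let $\kappa_I=\kappa\prod_{j\in I}(-\omega_j^2)$. The pair $(\kappa_I,M_I)$ also factorizes $\Upsilon$.

**Two pairings.** Let $\oint$ denote the coefficient of $dw/w$ in the expansion at $w=\infty$. For series in $w^{-1}$ without constant term, put
$$(\phi,\psi)=\oint\phi^*d\psi=\sum_k(-1)^{k-1}k\phi_k\psi_k .$$
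Define a symmetric bimultiplicative pairing $\langle\,,\rangle$ and a function $D$ by
$$\langle e^\phi,e^\psi\rangle=e^{(\phi,\psi)},\qquad\langle1+a/w,P\rangle=P(1/a),$$
$$D(e^\phi)=e^{\frac12((\phi,\phi)+\phi(i)+\phi(-i))},\qquad D(1+a/w)=1+a^2,\qquad D(PQ)=D(P)D(Q)\langle P,Q\rangle.$$
For small $a$ the rules for $1+a/w$ agree with those for $e^{\log(1+a/w)}$. Note that $D((1+a/w)^{-1})=1$.

There are unique $C_{jk}$, $j\le k$, with $D(M_I)=D(M)\prod_{j\le k\text{ in }I}C_{jk}$. Set
$$A^{-1}=\lambda^{r^2-r+1}\kappa\,M(i)M(-i)\,D(\hat Y^{-1}),$$
$$h_\beta=-\xi\log w-K\log\big(M\sqrt{1+w^{-2}}\big)+\sum_j\beta_j\log(Q_j/Q_j^\flat),$$
$$\begin{aligned}Z_\beta={}&\lambda^{-\xi^2}A^\chi\,D(M)^{K^2}\prod_{j\le k}C_{jk}^{\beta_j\beta_k}\cdot\kappa^{\xi K}\prod_j(-\omega_j^2)^{\xi\beta_j}\\&\times\exp\Big(\tfrac12(J_-,J_-)+\oint J\cdot dh_\beta-\oint V\,d\log Y\Big).\end{aligned}\tag{1.3}$$
Products of classes in $H^2(S)$ are intersection numbers. If $\beta_j=K$ for $j\in I$ and $\beta_j=0$ otherwise, we write $Z_I$. Its middle factors are $D(M_I)^{K^2}\kappa_I^{\xi K}$.

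**Theorem A.** *For all $r,\xi,N$ and every potential,*
$$\int_{\mathcal M}\Phi(\mathbb E)=[\Lambda^{-2rN}]\ r^2\sum_\beta SW(\beta)Z_\beta .$$

By passing to limits, the theorem applies to power series potentials with topologically nilpotent coefficients. Constant terms of the potential need not be small, since they multiply both sides by the same factor.

### 1.3 Consequences

Let $\mu(\gamma)=-\int_S\gamma\operatorname{ch}_2(\mathbb E)$ denote the Donaldson classes, and put $s_k=\sin(k\pi/2r)$.

**Corollary (Mariño–Moore formula).** *For $\gamma\in H^2(S)$, the integral $\int_{\mathcal M}e^{\mu(\gamma)+u\mu(\mathrm{pt})}$ is the coefficient of $\Lambda^{\rm vd}$ in*
$$r^{2-\chi}\Big(r\prod_{j<k}2s_{j+k}\Big)^{K^2}e^{\Lambda^2(\gamma^2/2+ru)}\sum_\beta SW(\beta)\prod_j\epsilon^{j\beta_j\xi}e^{\Lambda s_{2j}(2\beta_j-K)\gamma}\prod_{j<k}\Big(\frac{s_{k-j}}{s_{k+j}}\Big)^{(\beta_j-\beta_k)^2}.$$

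**Theorem B.** *Let $\mathsf c$ be a multiplicative characteristic class with $\mathsf c(0)=1$. There are invertible power series $\mathsf A,\mathsf B,\mathsf C_{jk}$ in $\Lambda$, depending only on $r$ and $\mathsf c$, such that $\int_{\mathcal M}\mathsf c(T^{\rm vir})$ is the coefficient of $\Lambda^{\rm vd}$ in*
$$r^{2-\chi}\mathsf A^\chi\mathsf B^{K^2}\sum_\beta SW(\beta)\prod_j\epsilon^{j\beta_j\xi}\prod_{j\le k}\mathsf C_{jk}^{\beta_j\beta_k}.\tag{1.4}$$
*Moreover $\mathsf A=\big(\sum_n\Lambda^{2n}\int_{K3^{[n]}}\mathsf c(T)\big)^{1/2}$. For $r=2$, $\mathsf C_{11}(\Lambda)=\mathsf B(-\Lambda)/\mathsf B(\Lambda)$.*

The universal $\mathsf c$ gives the virtual complex cobordism class. For $r=2$ this is the cobordism conjecture of [GK2].

For the $\chi_y$-genus we determine every series. Put
$$\Theta(z)=\prod_{n>0\text{ odd}}(1-p^nz)(1-p^n/z),\qquad\theta(z)=(1-z)\prod_{n>0}(1-p^{2n}z)(1-p^{2n}/z),$$
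$$\mathsf x(z)=\frac{1}{p\,(y^{-1/2}-y^{1/2})}\log\frac{\Theta(zy^{1/2})}{\Theta(zy^{-1/2})}=z-z^{-1}+O(p).$$
For $1\le j<r$, let $a_j\in\mathbb C[y^{\pm1/2}][[p]]$ be the unique series with constant term $ie^{\pi ij/r}$ such that
$$\mathsf x(a_j)=\mathsf x(a_j'),\qquad\text{where } a_j'=\epsilon^{-j}a_j .$$

**Theorem C.** *The normalized genus $y^{-\mathrm{vd}/2}\chi^{\rm vir}_{-y}(\mathcal M)$ is the coefficient of $p^{\rm vd}$ in (1.4), with*
$$\mathsf A=\prod_{n>0}\frac1{(1-p^{2n})^{10}(1-p^{2n}y)(1-p^{2n}/y)},$$
$$\mathsf C_{jk}=\frac{\theta(a_j/a_k')\,\theta(a_j'/a_k)}{\theta(a_j/a_k)\,\theta(a_j'/a_k')}\quad(j\ne k),\qquad \mathsf C_{jj}=\Big(\frac{\Theta(a_jy^{1/2})}{\Theta(a_j'y^{1/2})}\Big)^{r/2}\prod_{k\ne j}\mathsf C_{jk}^{-1/2},$$
$$\mathsf B=\frac1{\mathsf Y}\sum_{I}\ \prod_{j\le k\text{ in }I}\mathsf C_{jk}^{-1},\qquad\mathsf Y=\frac{\sum_{n_1+\dots+n_r=0}\,p^{\,r\sum n_j^2}\,y^{\frac12\sum_{j<k}(n_j-n_k)}}{\prod_{n>0}(1-p^{2rn})^r}.$$
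*All roots are chosen with positive constant term.*

For $r=2$ we have $a_1=-1$ and $a_1'=1$. With $\theta_3(p,z)=\sum_n p^{n^2}z^n$, this gives
$$\mathsf B=\frac{2\prod_{n>0}(1-p^{4n})^2}{\theta_3(p,y^{1/2})},\qquad\mathsf C_{11}=\frac{\theta_3(p,y^{1/2})}{\theta_3(-p,y^{1/2})}.$$
This is the conjecture of [GK1]. At $y=1$ it is the instanton part of the Vafa–Witten formula. We do not treat the monopole branch, or the product formula for the elliptic genus conjectured in [GK2].

**Method and credit.** We solve rank one by a loop equation, a geometric form of Nekrasov's $qq$-character [Nek], using techniques from matrix models [CE]. We then show that (1.3) reproduces itself under Mochizuki's recursion. Moving the resulting residue along a rational curve is the idea of [GNY]. Induction on the rank is also the strategy announced in [J].

## 2. Preliminaries

### 2.1 Results used

**Seiberg–Witten classes** [FM, Mo]. There are finitely many classes $b$ with $SW(b)\neq0$, called basic. They satisfy $b^2=bK$ and $SW(K-b)=(-1)^\chi SW(b)$, and $SW(0)=1$.

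On a K3 surface the only basic class is $0$. On a minimal surface of general type they are $0$ and $K$. On the other minimal surfaces they are numerically multiples of $K$, and $K^2=0$. On a blow-up with exceptional curve $E$, they are $b$ and $b+E$, each with invariant $SW(b)$.

**Mochizuki's formula** [Mo, Thm. 7.5.2]; see [GK3, §2.1] for the stable case. Mochizuki defines descendent integrals for all $(r,\xi,N)$, compatibly with twisting sheaves by $H$. We multiply his invariants of oriented sheaves by $r$, so that they equal the usual integrals in the stable case.

His formula is an $(r-1)$-fold iterated constant term. Summing the inner $r-2$ constant terms by the same formula in rank $r-1$ gives the following recursion. If $r\geq2$, $N>(r-2)\chi$, and $\xi H$ exceeds a constant depending only on $S,H,r$, then
$$\begin{aligned}\int_{\mathcal M}\Phi=-\frac r{r-1}\sum_{\beta_{r-1},\,n}SW(\beta_{r-1})\,[t^0]\ t^N\!\int&\ e\big(\mathcal O(\beta_{r-1})^{[n]}\big)\,\Phi(\mathbb F\oplus\mathbb E^\circ)\\&\times\frac{e(R\mathrm{Hom}(\mathbb F,\mathbb E^\circ))\,e(R\mathrm{Hom}(\mathbb E^\circ,\mathbb F))}{e(R\Gamma\mathbb E^\circ\otimes e^t)}.\end{aligned}\tag{2.1}$$
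The integral is over $S^{[n]}\times\mathcal M_{r-1}(\xi-\beta_{r-1},N-\chi+n)$. Here $t$ is an equivariant parameter, $\mathbb F=\mathcal I(\beta_{r-1})\otimes e^{-t}$, and $\mathbb E^\circ$ is the normalized universal sheaf of rank $r-1$ tensored with $e^{t/(r-1)}$.

**Nested Hilbert schemes** [EGL, Neg]. For $\mathbb E=\mathcal I(\xi)$ on $S^{[n]}\times S$, let $\mathbf Y(x)=\sum_k(-1)^kc_k(\mathbb E)x^{1-k}$. On $S^{[n,n+1]}$, let $l$ be the first Chern class of the length one quotient of the two sheaves. For a polynomial $\phi$, the push-forwards of $\phi(l)$ to $S^{[n]}\times S$ and to $S^{[n+1]}\times S$ are, respectively,
$$[x^{-1}]\ \phi(x)/\mathbf Y(x),\qquad[x^{-1}]\ \phi(x)\mathbf Y(x+K).\tag{2.2}$$

### 2.2 Identities for $Z_\beta$

For $Q=1+\omega/w$ and $Q^\flat=1+\omega^*/w$, the definition of $D$ gives
$$\frac{D(PQ^\flat)}{D(PQ)}=\omega^{-2}\frac{P(-\omega)}{P(1/\omega)}.\tag{2.3}$$

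**Lemma 1.**

(a) *The sum $\sum SW(\beta)Z_\beta$ is unchanged by permuting the $\omega_j$ or by replacing one $\omega_j$ with $\omega_j^*$, keeping $\kappa\prod\omega_j$ fixed.*

(b) *Adding $-K\log(cPP^*)$ to $J$, where $P(\infty)=1$, has the same effect on $Z_\beta$ as replacing $(\kappa,M)$ by $(c\kappa,PM)$ everywhere except in $A$.*

(c) *$(\kappa_I/\lambda^r)^r\langle M_I,\hat Y\rangle=D(\hat Y^{-1})$.*

*Proof.* (a) Permutations just permute the $\beta_j$. The replacement changes the sign of $A$, and acts on the other factors as $\beta_j\mapsto K-\beta_j$. Now use $SW(K-b)=(-1)^\chi SW(b)$.

(b) The addition changes $J_0$ by $-K\log c$ and $J_-$ by $-K\log P$. Expand (1.3), using $(\phi,\log(1+w^{-2}))=\phi(i)+\phi(-i)$ and $\beta_j^2=\beta_jK$.

(c) Let $\delta$ be a variation of $\eta=g_-$ with $\lambda$ and $w$ fixed. Put $\{F,G\}=\delta\log F\,d\log G-\delta\log G\,d\log F$. Since $\Upsilon/Y=1-Y^*/Y$, we have
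$$\{\Upsilon,Y\}-\{\Upsilon,Y^*\}=-\{Y,Y^*\}.$$
Let $\oint_I$ be the sum of the residues at $0$ and at the zeros of $M_I$, plus half the residues at $\pm i$. By the residue theorem it changes sign under $*$. Hence $\oint_I\{\Upsilon,Y\}=(\eta,\delta\eta)$. On the other hand, (1.2) gives
$$\oint_I\{\Upsilon,Y\}=r\,\delta\log\kappa_I+\delta\log\langle M_I,\hat Y\rangle+\tfrac12(\delta\eta(i)+\delta\eta(-i)).$$
So the quotient of the two sides of (c) is independent of $\eta$. It equals $1$ at $\eta=0$. ∎

### 2.3 Local functionals

Write $\tau_k=\operatorname{tr}x^k$. Consider a normalized linear functional $\langle\cdot\rangle$ on polynomials in the symbols $\int_S\gamma\tau_k$, for one or several sheaves, given for all $S$ and all auxiliary classes $\xi,\beta_j$. Call it *local* if its cumulants have the form
$$\Big\langle\int_S\gamma_1\tau_{k_1};\dots;\int_S\gamma_n\tau_{k_n}\Big\rangle=\int_S\gamma_1\cdots\gamma_n\,W_{k_1\dots k_n},$$
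where the $W$ are universal polynomials in $K,c_2$ and the auxiliary classes. Equivalently,
$$\log\Big\langle\exp\Big(-\int_S\sum t_k\tau_k\Big)\Big\rangle=\int_S\mathsf F(t)$$
for a universal series $\mathsf F$ in the $H^*(S)$-valued variables $t_k$.

The generating series of integrals over the $S^{[n]}$ is local, with or without a factor $e(\mathcal O(b)^{[n]})$. Indeed, the recursion of [EGL, §§3–4] expresses these integrals as universal polynomials in integrals over $S$. Multiplicativity under disjoint unions makes the logarithm linear in those integrals.

**Lemma 2.** *Let $\langle\cdot\rangle$ be local.*

(a) *For a linear combination $L$ of the unintegrated classes $\tau_k$, we have $\langle e^L\rangle=\exp(\langle L\rangle+c_2W_{LL}/2)$ in $H^*(S)$.*

(b) *Let $\Gamma_{kl}=\Gamma_{lk}$ be small universal polynomials in $K,c_2$ and the auxiliary classes. After inserting $\exp(-\frac12\int_S\sum\Gamma_{kl}\tau_k\tau_l)$, the logarithm above is again of the form $\int_S\mathsf F^\Gamma(t)$. Modulo $c_2$, $\mathsf F^\Gamma(0)$ is the stationary value*
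$$\mathsf F(\Gamma\nu)+\tfrac12\nu\cdot\Gamma\nu,\qquad\text{where }\nu=-\nabla\mathsf F(\Gamma\nu).\tag{2.4}$$

*Proof.* For dual bases $\gamma_a,\gamma^a$ of $H^*(S)$, we have $\sum_a\int\alpha\gamma_a\int\gamma^a\alpha'=\int\alpha\alpha'$ and $\sum_a\gamma_a\gamma^a=c_2$. So an $n$-th cumulant restricted to the diagonal acquires a factor $c_2^{n-1}$. This proves (a).

In (b), the cumulant expansion writes the logarithm as a sum over connected graphs, with vertices $W$ and edges $\Gamma$. By the same two identities, a graph with $b$ loops contributes the integral of $c_2^b$ times the product of its labels. The sum over trees is the usual Legendre transform (2.4). ∎

## 3. Rank one

Let $r=1$ and $Z^{\rm geo}=\sum_N\Lambda^{-2N}\int_{\mathcal M}\Phi$. We prove that $Z^{\rm geo}=Z_\emptyset$.

Let $\langle\cdot\rangle$ be the normalized expectation with weight $\Lambda^{-2N}\Phi$. Write
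$$\langle\log\mathbf Y(x)\rangle=u=u_0+u_1+u_2,$$
with $u_k$ valued in $H^{2k}(S)$. Then $\langle\operatorname{tr}F\rangle=\oint F\,du$. Let $B(x,x')$ be the degree zero part of the two-point polynomial $W$ of $\log\mathbf Y(x)$ and $\log \mathbf Y(x')$. Primes on functions denote $d/dx$.

On $S^{[n,n+1]}$, adding the point multiplies the weight by $\mathbf f(l)$, where $\mathbf f\equiv f\cdot(1+J')$ modulo $H^4$, and $f=\Lambda^2e^g$. If $J=V=0$ then $\mathbf f=f$.

Integrate over $S^{[n,n+1]}$ in the two ways (2.2). This shows that $\langle\mathbf Y(x+K)-\mathbf f/\mathbf Y(x)\rangle$ is a polynomial $P(x)$. By Lemma 2(a),
$$e^{u(x+K)}-\mathbf f\,e^{-u(x)}=P(x)\,e^{-c_2B(x,x)/2}.\tag{3.1}$$

### Degrees zero and one

In degree zero, (3.1) determines $e^{u_0}=x+O(x^{-1})$ recursively in $\Lambda$. Since $Y-f/Y=Y+Y^*$ is a polynomial in $x$, we get $e^{u_0}=Y$.

In degree one, (3.1) says that $\Upsilon u_1+KY'+Y^*J'$ is a polynomial in $x$. So $u_1dx$ is rational in $w$, and its only poles on $\mathbb C^*$ are simple poles at $\pm i$. Applying $*$ gives
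$$u_1+u_1^*=J'-K\Upsilon'/\Upsilon.$$
It follows that $u_1dx-d(J_-+h_\emptyset)$ is anti-invariant under $*$. It therefore has no residue at the fixed points $\pm i$. It is regular at $\infty$, since $u_1=-\xi/x+\cdots$, and hence also at $0$. So it vanishes:
$$u_1dx=d(J_-+h_\emptyset).\tag{3.2}$$

Variations of $J$ and $V$ give $\delta\log Z^{\rm geo}=\oint\delta J\cdot u_1dx-\oint\delta V\,du_0$. This is the variation of $\log Z_\emptyset$. Varying $J$ in (3.2) also gives
$$B(x,x')\,dx\,dx'=\frac{dw\,dw'}{(1+ww')^2},\qquad B(x,x)=\frac1{\lambda^2(w+w^{-1})^4}.$$

### Degree two

We may now take $J=V=0$. Use $\lambda$ and the coefficients $\eta_k$ of $\eta=g_-$ as parameters, so that $v=\lambda\eta_1$ and $f=\lambda^2e^{\eta+\eta^*}$. Let $\delta$ vary only the $\eta_k$ with $k\ge2$.

By (3.1), $u_2$ is rational, with poles only at $0$ and $\pm i$. Put
$$U=\tfrac12\big(u(x+K)+u(x)-\log(-f)\big)=U_0+U_1+U_2,\qquad T=\tanh U_0 .$$
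Then $U_1=u_1+Ku_0'/2$ and $U_2=u_2+KU_1'/2$. Near either branch point $x_\pm=x(\pm i)$, equation (3.1) says that
$$\log\cosh U+\tfrac K2U'+\tfrac{c_2}2B(x,x)$$
is a regular function of $x$.

Let the superscripts $e$ and $o$ denote even and odd parts under $*$. The odd parts in degrees one and two give
$$U_1^e=-\frac{KU_0'}{2T},\qquad U_2^e=-\frac K2\Big(\frac{U_1^o}T\Big)'.\tag{3.3}$$
The even part in degree two says that
$$TU_2^o+\tfrac12(1-T^2)\big((U_1^e)^2+(U_1^o)^2\big)+\tfrac K2(U_1^e)'+\tfrac{c_2}2B$$
is regular. Put $\sigma=x-x_\pm$ and write $T\sim c_\pm\sigma^{1/2}$. Then $U_1^e\sim-K/(4\sigma)$, $U_1^o=O(\sigma^{-1/2})$ and $B\sim-1/(16\sigma^2)$. Hence
$$U_2^o\sim-\frac{5K^2-c_2}{32\,c_\pm\sigma^{5/2}}.\tag{3.4}$$

Write $\delta\eta\,dx=d\psi$, with $\psi$ a polynomial in $w^{-1}$ without constant term. Put $G=\psi^*-\psi$, so that $dG=-2\,\delta U_0\,dx$. Since $U_2=O(x^{-2})$, we have $\oint\psi U_2dx=0$. Formula (1.1) and integration by parts now give
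$$\delta\log Z^{\rm geo}=\int_S\oint G\,U_2\,dx+\big(\tfrac14K^2-\chi\big)(\eta,\delta\eta).\tag{3.5}$$

We evaluate the even and odd contributions separately. Put $\rho=\log M-\eta/2$. By (1.2) and (3.2),
$$\frac{\delta U_0}T=\delta(\log\kappa+\rho+\rho^*),\qquad U_1^odx=-\tfrac K2d(\rho-\rho^*)+(K-\xi)\frac{dw}w.$$
So (3.3) gives
$$\oint GU_2^e\,dx=-K\oint\frac{\delta U_0}TU_1^o\,dx=K^2(\rho,\delta\rho)+K(\xi-K)\,\delta\log\kappa .$$

The form $GU_2^odx$ is $*$-invariant, so its $\oint$ is half the sum of its residues at $\pm i$. Near these points $G\sim-\frac43\delta c_\pm\,\sigma^{3/2}$. By (3.4) and Noether's formula, its contribution is
$$\frac{5K^2-c_2}{24}\,\delta\log(c_+c_-)=\big(\tfrac12K^2-\chi\big)\,\delta\big(\log\kappa+\rho(i)+\rho(-i)\big).$$

Substituting both contributions in (3.5), we obtain
$$\delta\log Z^{\rm geo}=\delta\log Z_\emptyset+\frac{K^2}2\,\delta\log\frac{D(\hat Y^{-1})}{\kappa\langle M,\hat Y\rangle}.$$
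The last term vanishes by Lemma 1(c).

It remains to check one potential for each $(\lambda,\eta_1)$. Take $\hat Y=1+\eta_1/w$. Then $f=\lambda^2-\lambda\eta_1x$, $\kappa=\lambda$ and $M=1$. The integrand is a rescaled total Chern class of the rank $n$ bundle $\mathcal O(\xi)^{[n]}$ on the $2n$-dimensional space $S^{[n]}$. Only $n=0$ contributes, so
$$Z^{\rm geo}=\lambda^{-2\chi-\xi^2+\xi K}=Z_\emptyset .$$
This proves Theorem A for $r=1$.

## 4. Induction on the rank

We prove Theorem A together with the assertion that each $Z_\beta$, divided by its value at the zero potential, generates a local functional. Both hold for $r=1$. Assume both in rank $r-1$.

### 4.1 An auxiliary curve

Introduce variables $\lambda_0,b_0$, and put
$$X=1-\tfrac{r-1}rb_0^2,\qquad\Delta=r^2+(r-1)^2b_0^2,\qquad q=\lambda_0^{2r}X,\qquad t=\lambda_0X/b_0 .$$
Let $\mathcal R=R[\lambda_0^{\pm1},b_0,\Delta^{-1}]$. Consider the equations
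$$\lambda^{2r-1}b\,e^{-g_0}=\lambda_0^{2r-1}b_0,\qquad\lambda^{2r}(1-b^2-bv/\lambda)e^{-g_0}=q,\qquad rv+\lambda(b-g_1)=0.\tag{4.1}$$
Modulo $\mathfrak m$ they are solved by $(\lambda,b,v)=(\lambda_0,b_0,-\lambda_0b_0/r)$, and the Jacobian there is a unit times $\Delta$. So this solution lifts uniquely to $\mathcal R$. Put
$$Y=(\lambda w)^r\hat Y,\qquad\hat Y=(1-b/w)\,e^{g_-}.$$

Let $s=w-w^{-1}$ and $F_r(s)=(w^r-w^{*r})/(w-w^*)$. Then
$$\Upsilon/(w+w^{-1})\equiv\lambda_0^r\big(F_r(s)-b_0F_{r-1}(s)\big)\bmod\mathfrak m .\tag{4.2}$$
So (1.2) and (1.3) make sense for this curve, with the $\omega_j$ algebraic in $b_0$. Call the resulting expressions $\tilde Z_\beta$. Lemma 1(a),(b) apply to them.

**Lemma 3.** *The sum $\tilde Z=\sum SW(\beta)\tilde Z_\beta$ lies in $\mathcal R$. At $b_0=0$ it equals $\sum SW(\beta)Z_\beta$, with $\Lambda=\lambda_0$.*

*Proof.* By Hensel's lemma applied to (4.2), $\mathcal R$ contains the unit $\kappa\prod\omega_j$, the coefficients of $\mu$, and the symmetric polynomials in the roots $\omega_j^{-1}-\omega_j$. Evaluating (4.2) at $s=\pm2i$ gives $\prod(\omega_j+\omega_j^{-1})^2\equiv\Delta$, which is a unit.

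Regard the $\omega_j$ as indeterminates. By Lemma 1(a), it suffices to show that $\tilde Z$ has no poles along $\omega_j=\omega_k$ or $\omega_j=\omega_k^*$, for $j\neq k$.

If $S$ is minimal, the factor $D(M)^{K^2}\prod C_{jk}^{\beta_j\beta_k}$ is either $1$ or a positive power of some $D(M_I)$. It has no such poles. In general $\tilde Z$ is a sum of this kind, multiplied, for each blow-up class $E$, by
$$\sum_ID(M_I)^{-1}\kappa_I^{\xi E}\exp\Big(-\oint(J\cdot E)\,d\log\big(M_I\sqrt{1+w^{-2}}\big)\Big).$$
This factor has at most a simple pole along each divisor in question. It is invariant under the reflection fixing that divisor, so it has no pole there.

At $b_0=0$ we have $b=0$, and (4.1) becomes the system of §1.2. ∎

### 4.2 The wall-crossing term

Multiply the expression following $[t^0]$ in (2.1) by $q^{-N}SW(\beta_{r-1})$, and sum over all $N$, $n$ and $\beta_{r-1}$. Evaluate the rank $r-1$ integrals by Theorem A. The result is the part with integral powers of $q$ of a series
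$$(r-1)^2\sum_\beta SW(\beta)\,\mathsf H_\beta,$$
where $\mathsf H_\beta$ comes from the term $(\beta_1,\dots,\beta_{r-2})$ in rank $r-1$.

For fixed $t$, these are Laurent series in
$$u=(q/t^{2r})^{1/(2r-2)}=(b_0^{2r}X^{1-2r})^{1/(2r-2)}.$$
This is a local coordinate at $b_0=\infty$. At that point, $r-2$ roots of (4.2) tend to the roots of $F_{r-1}$, and we label them as in rank $r-1$. For the remaining root we choose $\omega_{r-1}\sim1/b_0$.

**Lemma 4.** *$\mathsf H_\beta$ is the expansion of $\tilde Z_\beta$ at $b_0=\infty$.*

*Proof.* Put $f=qe^g$ and $P=1+1/(bw)$. By (4.1),
$$x+t=\lambda w(1-b/w)P=-\lambda bPP^*,\qquad f/t=\lambda^{2r-1}b\,e^{g_-+g_-^*}.\tag{4.3}$$

**Step 1: $\beta_{r-1}=0$.** For $n>0$ the bundle $\mathcal O^{[n]}$ has a nowhere vanishing section, so only $n=0$ contributes. The sheaf $\mathbb F=\mathcal O\otimes e^{-t}$ contributes $(f(-t)/t)^{-\chi}e^{-V(-t)}$.

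The Euler classes reduce to $e(R\mathrm{Hom}(\mathbb E^\circ,\mathbb F))$. By Serre duality and (1.1), the rank $r-1$ data are
$$f^\circ=-\frac f{t(x+t)},\qquad J^\circ=J-K\log(-x-t),\qquad V^\circ=V .$$
These are expanded about $x=t/(r-1)$, and $f^\circ$ plays the role of $\Lambda^{2r-2}e^g$.

The corresponding curve is
$$Y^\circ=Y/(x+t)=(\lambda w)^{r-1}e^{g_-}/P.$$
Indeed, (4.1) and (4.3) give $Y^\circ Y^{\circ*}=(-1)^{r-1}f^\circ$ and $Y^\circ=x^{r-1}-tx^{r-2}+\cdots$.

Since $\Upsilon=(x+t)\Upsilon^\circ$, uniqueness of factorization gives $M=PM^\circ$ and $\kappa=\lambda b\kappa^\circ$. By Lemma 1(b), the extra term of $J^\circ$ makes exactly this replacement. The $V$-terms add up to $-\oint V\,d\log Y$.

For the remaining factor we use
$$D(Pe^{-g_-})=P(i)P(-i)\,D(e^{-g_-})\,e^{-g_-(b)},\qquad D(\hat Y^{-1})=D(e^{-g_-})\,e^{g_-(b^*)}.$$
Together with (4.3) at $w=b$, these give $(A^\circ)^{-1}f(-t)/t=A^{-1}$. Hence $\mathsf H_\beta=\tilde Z_\beta$, identically in the intersection numbers.

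**Step 2: reduction to one surface.** The last Euler class factor in (2.1) is a monomial in $\pm rt/(r-1)$ times the exponential of an expression at most bilinear in the descendents of $\mathbb F$ and $\mathbb E^\circ$. By induction and Lemma 2(b), the normalized $\mathsf H_\beta$ generates a local functional.

It also follows that $\mathsf H_\beta/\tilde Z_\beta$ is multiplicative in the intersection numbers, with universal factors. By Step 1, only the factors belonging to
$$\beta_{r-1}^2,\qquad\beta_{r-1}\beta_j,\qquad\beta_{r-1}\xi,\qquad\beta_{r-1}J$$
can be nontrivial. All of them are detected on a K3 surface blown up at one point, with $\beta_{r-1}=E=K$ and the other $\beta_j\in\{0,K\}$.

So let $I\subset\{1,\dots,r-2\}$ and $I'=I\cup\{r-1\}$. We must prove $\mathsf H_{I'}=\tilde Z_{I'}$ on this surface, where $K^2=-1$.

**Step 3: the blown-up K3 surface.** The class $e(\mathcal O(E)^{[n]})$ is that of $E^{[n]}=\mathbb P^n$. Over it,
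$$\mathbb F=\mathcal O\otimes e^{-t}+\mathbb G,\qquad\mathbb G=\mathcal O_E(-n-1)\otimes e^\zeta,\qquad\zeta=-t-c_1(\mathcal O_{\mathbb P^n}(1)).$$
Integration over $\mathbb P^n$ is $(-1)^n\operatorname{Res}_{\zeta=-t}(\zeta+t)^{-n-1}(\cdot)\,d\zeta$. The summand $\mathbb G$ has weight $(f(\zeta)/t)^ne^{-K\cdot J(\zeta)}$.

We have $\operatorname{ch}(\mathbb G^\vee)\operatorname{td}(S)=-e^{-\zeta}(E+(n+1)\mathrm{pt})$. So, by Serre duality, the two Euler classes involving $\mathbb G$ make the following changes:

- they add $K\log(-(x-\zeta)^2)$ to $J^\circ$;
- they add $(n+1)\log(x-\zeta)+n\log(\zeta-x)$ to $V^\circ$.

Write $\zeta=x(1/\omega)$, with $\omega$ near $1/b$, and put $Q=1+\omega/w$. Then
$$x-\zeta=-(\lambda/\omega)QQ^*=\lambda wQQ^\flat.$$
By Lemma 1(b), the first change replaces $(\kappa_I,M_I)$ by $(-\omega^2\kappa_I/\lambda^2,\,M_IQ^{-2})$. The second contributes $(-1)^{(r-1)(n+1)}(Y^\circ)^{-2n-1}$, evaluated at $w=1/\omega$. Finally, $\xi$ is replaced by $\xi-K$.

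Collect these factors, using $J(\zeta)=\oint J\,d\log(x-\zeta)$. We get
$$\frac{\mathsf H_{I'}}{\tilde Z_I}=\sum_{n\ge0}\operatorname{Res}_{\zeta=-t}\Big(\frac{Y^*}Y\Big)^n\frac{(-1)^{r-1}\Omega\,d\zeta}Y,$$
where $Y$ and $Y^*$ are evaluated at $w=1/\omega$, and
$$\Omega=-\frac{\kappa_I\omega^2}\lambda\,\frac{D(M_I)}{D(M_IQ^{-2})}\cdot(-\omega^2)^{\xi K}\exp\oint(K\cdot J)\,d\log\frac Q{Q^\flat}.$$

The function $(\zeta+t)Y^*/Y$ is regular at $\zeta=-t$ and small. By Lagrange inversion, the sum is the residue of $(-1)^{r-1}\Omega\,d\zeta/\Upsilon$ at the nearby zero of $\Upsilon$. This zero is $\omega=\omega_{r-1}$.

At this point $M_I=\hat MQ$, where $\hat M$ is the common factor of $M_I$ and $M_{I'}$. We compute
$$(-1)^{r-1}\Upsilon'=-\frac{\kappa_I}\lambda(1+\omega^2)\hat M(1/\omega)\hat M(-\omega),\qquad\frac{D(\hat MQ)}{D(\hat MQ^{-1})}=(1+\omega^2)\hat M(1/\omega)^2 .$$
So the residue equals
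$$\omega^2\frac{\hat M(1/\omega)}{\hat M(-\omega)}\cdot(-\omega^2)^{\xi K}\exp\oint(K\cdot J)\,d\log\frac Q{Q^\flat}.$$
By (2.3) and $K^2=-1$, this is $\tilde Z_{I'}/\tilde Z_I$. ∎

Locality is a system of linear relations among cumulants. It holds for $\tilde Z_\beta$ at $b_0=\infty$ by Step 2, so it persists under analytic continuation to $b_0=0$. There the $\omega_j$ are regular and are those of §1.2, up to the operations of Lemma 1(a). This proves locality of $Z_\beta$ in rank $r$.

### 4.3 Moving the residue

Take the coefficients of the potential to be independent nilpotent variables, and give the coefficient of $x^k$ weight $k$. Both sides of Theorem A have weight $\mathrm{vd}$. By homogeneity and Lemma 3, the weight $\mathrm{vd}$ part of $\tilde Z$ is
$$\lambda_0^{-2rN}\varphi(b_0)=q^{-N}X^N\varphi(b_0),\qquad\varphi\in R[b_0,\Delta^{-1}].$$
The right side of Theorem A is $r^2\varphi(0)$.

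When (2.1) applies, Lemma 4 gives
$$\int_{\mathcal M}\Phi=-r(r-1)\operatorname{Res}_{b_0=\infty}X^N\varphi\,d\log u .$$
The form $d\log u$ has residue $r/(r-1)$ at $b_0=0$. Its simple poles at $X=0$ are cancelled, because $N>0$. The residue theorem gives
$$\int_{\mathcal M}\Phi-r^2\varphi(0)=r(r-1)\sum_{\Delta=0}\operatorname{Res}\,X^N\varphi\,d\log u .\tag{4.4}$$

Now start from arbitrary $(\xi,N)$ and twist by $kH$. Then $\xi$ becomes $\xi+rkH$, $N$ becomes $N(k)=rH^2k^2/2+O(k)$, and $\mathrm{vd}$ is unchanged. Equation (4.4) holds for $k\gg0$.

Its left side is a polynomial in $k\in\mathbb Z$. For the integral, this holds because twisting changes descendents polynomially. For $\varphi(0)$, it holds because the roots of unity $\epsilon^{j\beta_j\xi}$ are unchanged, and all other dependence on $\xi$ is through exponentials of nilpotents.

At $\Delta=0$ we have $X=X_0=(2r-1)/(r-1)>1$, and the $\omega_j$ are finite and nonzero. So by (1.3) the right side of (4.4) is $X_0^{N(k)}e(k)$, where $e(k)$ is a finite sum of polynomials times nonzero exponentials in $k$.

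Hence $e(k)$ decays faster than every exponential. Such a sum must be zero, since it satisfies an invertible linear recurrence. The polynomial on the left therefore vanishes for all $k$, including $k=0$. This proves Theorem A. ∎

**Proof of the Corollary.** Take $g=0$, $J=\gamma x$ and $V=ux^2/2$. Then
$$\lambda=\Lambda,\qquad v=0,\qquad\omega_j=-ie^{\pi ij/r},\qquad\kappa=\Lambda^r,\qquad M(i)M(-i)=\prod_j(1-\epsilon^j)=r.$$
From $D(M)=\prod_{j\le k}(1+\omega_j\omega_k)$ and (2.3), we get
$$D(M)=r\prod_{j<k}2s_{j+k},\qquad C_{jk}=\frac{s_{j+k}^2}{s_{k-j}^2}\quad(j\neq k),\qquad C_{jj}=\prod_{k\ne j}C_{jk}^{-1/2}.\tag{4.5}$$
Substitute these into (1.3). ∎

## 5. Proof of Theorem B

We first remove the dependence on $\xi$. Put $\alpha=\xi/r$ and $\bar{\mathbb E}=\mathbb E\otimes e^{-\alpha}$. By (1.1), the insertion for $\mathbb E$ with potential $(g,J,V)$ equals the insertion for $\bar{\mathbb E}$ with potential
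$$\big(g,\ J+\alpha g,\ V+\alpha J+\tfrac12(\alpha^2-\alpha K)g\big).$$
This substitution changes $\log Z_I|_{\xi=0}$ by
$$-\xi J_0-\tfrac r2\alpha^2g_0+\alpha K\Big(\tfrac r2g_0+\log\frac{D(\hat Y^{-1})}{\langle M_I,\hat Y\rangle}\Big).$$
By Lemma 1(c) and $g_0=2r\log(\lambda/\Lambda)$, the exponential of this is exactly the $\xi$-dependent factor of $Z_I$, divided by $\Lambda^{r\xi K-\xi^2}\prod_{j\in I}\epsilon^{j\xi K}$. The same follows for all $\beta$ by linearity in the numbers $\xi\beta_j$. So Theorem A is equivalent to
$$\int_{\mathcal M}\Phi(\bar{\mathbb E})=[\Lambda^{\rm vd}]\ r^2\sum_\beta SW(\beta)\prod_j\epsilon^{j\beta_j\xi}\cdot\Lambda^{(r^2+1)\chi}Z_\beta|_{\xi=0}.\tag{5.1}$$

Let $\ell=\log\mathsf c$, and treat its coefficients as formal variables. In terms of the Chern roots $e_a$ of $\bar{\mathbb E}$,
$$\mathsf c(T^{\rm vir})=\exp\Big(-\int_S\sum_{a,b}\big(\partial^{-2}-\tfrac K2\partial^{-1}+\tfrac{K^2+c_2}{12}\big)\ell\,(e_a-e_b)\Big).\tag{5.2}$$
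Apply Lemma 2(b) to each term of (5.1). The term's value at the zero potential is multiplied by the exponential of a universal linear combination of $\chi$, $K^2$ and the $\beta_j\beta_k$. This proves (1.4).

Put $\mathsf D_I=\mathsf B\prod_{j\le k\text{ in }I}\mathsf C_{jk}$. The constant terms of $\mathsf B$ and $\mathsf C_{jk}$ are given by (4.5), and $\mathsf A(0)=1$.

The substitution $(\Lambda,\lambda,w)\mapsto(-\Lambda,-\lambda,-w)$ preserves $x$, $Y$, $D$ and $\oint$. At the zero potential, $-\omega_j=\omega_{r-j}^*$. Hence
$$\mathsf A(-\Lambda)=\mathsf A(\Lambda),\qquad\mathsf D_I(-\Lambda)=\mathsf D_{\{j\,:\,r-j\notin I\}}(\Lambda).\tag{5.3}$$
This gives the assertion for $r=2$.

On a K3 surface, (1.4) equals $\mathsf A^2$. On an elliptic K3 surface with a section, every even $\mathrm{vd}\ge0$ occurs for some $\xi,H$ with $\gcd(r,\xi H)=1$. The moduli space is then deformation equivalent to $K3^{[\mathrm{vd}/2]}$ [Yo]. Since $\mathsf A$ is even, this determines it. ∎

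## 6. Proof of Theorem C

Both sides are Laurent polynomials in $y^{1/2}$, so we may take $y=e^{-m}$ with $m>0$. Choose
$$\mathsf c(u)=\frac{u/2}{\sinh(u/2)}\cdot\frac{\sinh((u+m)/2)}{\sinh(m/2)},\qquad\Lambda=2p\sinh(m/2).$$
Then $y^{-\mathrm{vd}/2}\chi_{-y}^{\rm vir}(\mathcal M)$ is the coefficient of $p^{\rm vd}$ in (1.4). The formula for $\mathsf A$ follows from Theorem B and the Göttsche–Soergel formula [GS].

By [KLT, Main Theorem], when $\gcd(r,\xi H)=1$, blowing up a point and pulling back $\xi$ multiplies the generating series by $\mathsf Y$. Apply this to the K3 surfaces of §5, in all even residue classes of $\mathrm{vd}$ modulo $2r$. The series $\sum_I\mathsf D_I^{-1}$ is even by (5.3), so it equals $\mathsf Y$. This is the formula for $\mathsf B$.

It remains to compute $\mathsf D_{I'}/\mathsf D_I$ for $I'=I\sqcup\{j\}$.

### 6.1 The stationary point

The coefficient of $c_2$ in Lemma 2(b) is independent of $I$. So we may use (2.4), with $\nu=\nu_0+K\nu_1+K^2\nu_2$.

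Write the stationary potential as $(g,\,J=K\phi,\,V)$, and put
$$\Psi_I=M_I^2\,(1+w^{-2})\,e^{-2\phi_-}.$$
Differentiating (1.3) in $V$ and $J$ gives the one-point functions $u_0=\log Y$ and $u_1dx=-\frac K2d\log\Psi_I$. Put $\ell_2(u)=\ell(u)+\ell(-u)$. By (1.1) and (5.2), the stationarity equations in degrees zero and one are
$$\begin{aligned}g(x)&=\oint\ell_2(x-x')\,d\log Y(x'),\\ \phi(x)&=\oint\ell(x'-x)\,d\log Y(x')-\tfrac12\oint\ell_2(x-x')\,d\log\Psi_I(x').\end{aligned}\tag{6.1}$$
In particular $g$ and $\nu_0$ are independent of $I$.

At this $\nu_0$, the coefficient of $K^2$ in (2.4) is independent of $\nu_2$ and quadratic in $\nu_1$. By Lemma 1(b), after restoring the value at the zero potential, it depends on $I$ only through $\log D(M_Ie^{-\phi_-})$. Thus its Hessian is independent of $I$.

For two quadratic functions with the same Hessian, the difference of the critical values is their difference at the midpoint of the critical points. Combining this with (2.3) gives
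$$\Big(\frac{\mathsf D_{I'}}{\mathsf D_I}\Big)^4=\frac{\Psi_I\Psi_{I'}}{(\Psi_I\Psi_{I'})^*}\bigg|_{w=-\omega_j}.\tag{6.2}$$
Here the factor $(1+w^{-2})^2(Q_jQ_j^\flat)^2$ of $\Psi_I\Psi_{I'}$ supplies the required $\omega_j^{-8}$.

The formal solutions of (6.1) converge for small $p$. To see this, take $g,\phi$ in the Banach space of bounded holomorphic functions on a fixed small disc about $x=0$, and integrate over $|w|=2$. The right sides are holomorphic in $(\Lambda,g,\phi)$, and are independent of $(g,\phi)$ at $\Lambda=0$. The implicit function theorem applies. Fix a small $p\ne0$.

### 6.2 The elliptic curve

Let $\Sigma$ be the slit $x(\{|w|=1\})$, and identify its complement with $|w|>1$. For $F=Y^{1/r}$ and $F=\Psi_I$, form
$$F(x)\exp\oint\log\frac{2\sinh((x-x')/2)}{x-x'}\,d\log F(x').$$
Call the results $\mathcal Y$ and $\mathcal P$. Outside the contour they equal $\exp\oint\log\big(2\sinh\frac{x-x'}2\big)\,d\log F(x')$. So $\mathcal Y$ is antiperiodic and $\mathcal P$ is periodic under $x\mapsto x+2\pi i$.

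We have $Y^{1/r}(Y^{1/r})^*=-\Lambda^2e^{g/r}$ and $\Psi_I\Psi_I^*=\mathrm{const}\cdot\Upsilon^2e^{-2\phi}$. Substituting (6.1) gives, near $\Sigma$,
$$\mathcal Y\mathcal Y^*=p^2\,\mathcal Y(x+m)\,\mathcal Y(x-m),\tag{6.3}$$
$$\mathcal P\mathcal P^*=\mathrm{const}\cdot\mathcal P(x+m)\,\mathcal P(x-m)\,\frac{(\mathcal Y^r-\mathcal Y^{*r})^2}{\mathcal Y(x-m)^{2r}}.\tag{6.4}$$

Put $z(x)=\mathcal Y(x)/(p\,\mathcal Y(x+m))$. This is holomorphic and nonzero on the cylinder $\mathbb C/2\pi i\mathbb Z$ slit along $\Sigma$ and $\Sigma-m$. It tends to $p^{-1}y^{\pm1/2}$ as $\operatorname{Re}x\to\pm\infty$. Near $\Sigma$ we have $z/w\to1$ as $p\to0$, and (6.3) says
$$z^*(x)=p^2z(x-m).$$

Add the two ends of the cylinder, and glue the two slits crosswise by translation. The result is a compact Riemann surface of genus one. On it, $d\log z$ is a holomorphic form with periods $2\pi i$ and $\log p^2$. So $z$ identifies it with $\mathbb C^*/p^{2\mathbb Z}$.

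The function $e^x$ continues meromorphically to $z\in\mathbb C^*$, and $z\mapsto p^2z$ multiplies it by $e^m$. Its zeros and poles are simple and lie over the two ends. Hence
$$e^x=\mathrm{const}\cdot\Theta(zy^{1/2})/\Theta(zy^{-1/2}).$$

The points $w=-\omega_j$ and $w=1/\omega_j$ have the same $x$. Since $Y=Y^*$ there, they also have the same $z^r$. Their limits as $p\to0$ now show that their $z$-coordinates are $a_j$ and $a_j'$.

### 6.3 Solving for $\mathcal P$

Put $z_k(x)=p^{2k}z(x-km)$ and
$$\Pi_+=\prod_{k>0}\big(1-(z_k/z_0)^r\big),\qquad\Pi_-=\prod_{k<0}\big(1-(z_0/z_k)^r\big).$$
Crossing $\Sigma+km$ interchanges $z_k$ and $z_{k+1}$. So $\Pi_\pm$ are single valued on the twice slit cylinder.

By the maximum principle, $|z|$ lies between $1$ and $|p|^{-2}$, up to factors tending to $1$ as $p\to0$. Outside the neighbourhoods $|w|\le2$ of the two slits, the bounds improve to $2$ and $|p|^{-2}/2$. Thus the products converge, and outside those neighbourhoods they are bounded and bounded away from zero.

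Near $\Sigma$ we have $z_1/z_0=\mathcal Y^*/\mathcal Y$, and
$$\Pi_+^*=\big(1-(z_0/z_1)^r\big)\,\Pi_+(x-m),\qquad\Pi_-^*=\frac{\Pi_-(x-m)}{1-(z_1/z_0)^r}.$$
Define
$$\Xi_I=\frac{\mathcal P(x)}{\mathcal P(x+m)}\cdot\frac{\Pi_-}{\Pi_+}\cdot\frac{e^{rx/2}}{\mathcal Y(x+m)^r}.$$
These identities, with (6.3) and (6.4), give
$$\Xi_I^*(x)=\mathrm{const}\cdot z(x-m)^{-r}\,\Xi_I(x-m).$$
So $\Xi_I$ is meromorphic on $\mathbb C^*$ and satisfies $\Xi_I(p^2z)=\mathrm{const}\cdot z^{-r}\Xi_I(z)$.

We read off its divisor. It vanishes to order $r$ at the end $\operatorname{Re}x=-\infty$. Near $\Sigma$ it is a unit times $\Psi_IY/\Upsilon$, hence a unit times $w^{r-1}M_I/M_I^*$. It has no other zeros or poles modulo $p^{2\mathbb Z}$.

Put $\sigma_k=-1$ for $k\in I$ and $\sigma_k=1$ otherwise. Then
$$\Xi_I=\mathrm{const}\cdot\Theta(zy^{1/2})^r\prod_k\Big(\frac{\theta(z/a_k)}{\theta(z/a_k')}\Big)^{\sigma_k}.\tag{6.5}$$
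Indeed, the quotient of the two sides has no zeros or poles and has constant multiplier. So it is a monomial in $z$. Its exponent is zero, as one sees by letting $p\to0$ on $|w|=2$.

At $w=-\omega_j$ we have $z_0^r=z_1^r$. There $\Pi_-/\Pi_-^*=1$ and $\Pi_+/\Pi_+^*=-1$. The other factors relating $\Xi_I$ to $\Psi_I$ are $*$-invariant. So in (6.2) we may replace $\Psi_I\Psi_{I'}$ by $\Xi_I\Xi_{I'}$.

In this product the factors with $k=j$ cancel, and (6.5) gives
$$\Big(\frac{\mathsf D_{I'}}{\mathsf D_I}\Big)^4=\Big(\frac{\Theta(a_jy^{1/2})}{\Theta(a_j'y^{1/2})}\Big)^{2r}\prod_{k\ne j}\Big(\frac{\theta(a_j/a_k')\,\theta(a_j'/a_k)}{\theta(a_j/a_k)\,\theta(a_j'/a_k')}\Big)^{-2\sigma_k}.$$
The constant terms are positive by (4.5), which fixes the fourth root. Since $\mathsf D_{I'}/\mathsf D_I=\mathsf C_{jj}\prod_{k\in I}\mathsf C_{jk}$, this gives the stated formulas for all the $\mathsf C_{jk}$. Theorem C is proved. ∎
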